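# The Ernst–Brito conjecture for isotropic hard spheres with arbitrary inelasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spatially homogeneous Boltzmann equation for inelastic hard spheres in $\mathbb R^3$. For every restitution coefficient $\alpha\in[0,1)$ we prove that there is exactly one isotropic self-similar profile. It attracts every isotropic solution of finite energy, in all polynomially weighted $L^1$ norms and at an algebraic rate. Uniqueness and convergence were previously known only for $\alpha$ close to $1$, even for isotropic solutions. The proof rests on a new comparison principle for the nonlinear hard-sphere equation.

## 1. Introduction

Fix $\alpha\in[0,1)$ and put $\varepsilon=(1-\alpha)/2\in(0,\frac12]$ and $\beta=1-\varepsilon$. A collision with impact direction $n\in\mathbb S^2$ sends $(v,v_*)$ to
$$v'=v-\beta(u\cdot n)n,\qquad v_*'=v_*+\beta(u\cdot n)n,\qquad u=v-v_* .$$
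The Boltzmann equation is
$$\partial_tf=Q(f,f),\qquad \int Q(f,g)\varphi=\frac12\iint K_\varphi(v,v_*)f(v)g(v_*)\,dv\,dv_*,\tag{1.1}$$
where
$$K_\varphi=\frac1{2\pi}\int_{\mathbb S^2}|u\cdot n|\,\big[\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*)\big]\,dn .$$
Equivalently, collisions occur at rate $|u|$, and $v'$ is uniform on the sphere with centre $v-\beta u/2$ and radius $\beta|u|/2$.

We write $m_k(f)=\int|v|^kf$, $L^1_k=L^1((1+|v|)^kdv)$ and $D_\theta f(v)=\theta^{-3}f(v/\theta)$. Then $Q(D_\theta f,D_\theta f)=\theta D_\theta Q(f,f)$. A *density* means a probability density, and *isotropic* means rotation invariant. A *profile* is a density $G\in L^1_3$ with
$$Q(G,G)=\operatorname{div}(vG).$$
Equivalently, $D_{1/t}G$ solves (1.1). This solution is the *homogeneous cooling state*, the reference state of granular kinetic theory. Ernst and Brito [EB] conjectured that it is the universal long-time limit of (1.1); see also [MM2, §5].

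### Previous results

- For the Maxwell model, whose collision rate does not depend on $|u|$, the conjecture was proved by Fourier methods [BC, BCT].
- For hard spheres with general $\alpha$, Mischler and Mouhot [MM2], building on [BGP], constructed a smooth isotropic profile with exponential tails. They also proved Haff's law in the form $m_2(f_t)\asymp t^{-2}$ for data in $L^1_2\cap L^p$, $p>1$.
- For $\alpha$ sufficiently close to $1$, Mischler and Mouhot [MM3] proved uniqueness and convergence by perturbing the elastic equation.
- For strong inelasticity, Alonso, Bagland, Cañizo, Lods and Throm [ABCLT] proved uniqueness in one dimension for the rate $|u|^\gamma$ with $\gamma$ small, by perturbing the Maxwell model.

I know of no earlier uniqueness or convergence theorem for hard spheres away from the elastic limit.

### New results

**Theorem 1.** *Let $\alpha\in[0,1)$.*

1. *There is exactly one isotropic profile $G$.*
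2. *Let $f_0$ be any isotropic density with finite energy, and let $f_t$ solve (1.1). For every $k\ge0$ there is $C=C(\alpha,k,f_0)$ such that*
$$\big\|t^{-3}f_t(\cdot/t)-G\big\|_{L^1_k}\le C\,t^{-1/16}\qquad(t\ge1).$$

*In particular Haff's law holds with a constant independent of the initial datum:*
$$t^2m_2(f_t)=m_2(G)+O(t^{-1/16}).$$

The proof does not perturb any known case. Define
$$c=\tfrac34\beta\varepsilon,\qquad \chi=\varepsilon\,\mathbf 1_{\{\varepsilon\le1/6\}},\qquad \psi_a(r)=\Big(1+\chi-\frac ar\Big)\mathbf 1_{r>a},\qquad \Theta_f(a)=\int\psi_a(|v|)f\,dv .$$
Write $f\preceq g$ if $\Theta_f\le\Theta_g$ on $(0,\infty)$. When $\chi=0$, this says that the Newtonian potential of $f$ dominates that of $g$.

**Theorem 2 (comparison principle).** *Let $g,\tilde g\in C([0,s_1];L^1_3)$ be isotropic densities solving*
$$\partial_sg=Q(g,g)-c\,m_1(g)\operatorname{div}(vg).\tag{1.2}$$
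*If $g_0\preceq\tilde g_0$, then $g_s\preceq\tilde g_s$ for all $s\in[0,s_1]$.*

Equation (1.2) is (1.1) in different units of velocity and time, and it has the same scaling invariance. Theorem 2 therefore lets us use the homogeneity argument of Bénilan and Crandall [BeC] from nonlinear diffusion: the rescaled solution is monotone in time.

Isotropy is essential to the method. The conjecture for anisotropic data, which [MM3] covers for $\alpha$ near $1$, remains open for general $\alpha$. The exponent $1/16$ is not claimed to be sharp.

### Standard facts used

**(F1)** [MMR, Theorem 1.2 and Remarks 1.3; MM2, §1.1]. For every density $f_0\in L^1_2$, equation (1.1) has a unique solution in $C(\mathbb R_+;L^1_2)\cap L^1_{\rm loc}(\mathbb R_+;L^1_3)$. This is the solution meant in Theorem 1. By uniqueness it is isotropic if $f_0$ is. Since $K_{|v|^2}=-\beta\varepsilon|u|^3$,
$$\frac d{dt}m_2=-\frac{\beta\varepsilon}2\iint|u|^3ff_* .\tag{1.3}$$

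**(F2)** Povzner estimates [BGP; MMR; MM2, §3]. For $k>2$, the quantity $\sup_{t\ge1}m_k(f_t)$ is bounded in terms of $k$ and an upper bound on $m_2(f_0)$. Moments that are initially finite remain bounded. These estimates also follow from the elastic Povzner inequality. Indeed $v'=\varepsilon v+\beta v'_{\rm el}$, and likewise for $v'_*$, so $K_\varphi\le\beta K_\varphi^{\rm el}$ for convex $\varphi$.

Sections 2–4 prove Theorem 2, and Sections 5–6 prove Theorem 1.

## 2. The isotropic collision kernel

Set
$$b=\frac1{1+\varepsilon},\qquad\kappa=1-\varepsilon^2,\qquad\lambda=\frac\varepsilon\beta\le1,\qquad\mu=\frac{1+\varepsilon}\beta .$$
Inequalities between kernels are understood almost everywhere.

Let a particle of speed $X$ meet a particle of speed $Y$, with independent uniform directions. Their components $x,y$ along $n$ are uniform on $[-X,X]$ and $[-Y,Y]$. The mean collision rate is
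$$\nu(X,Y)=\max(X,Y)+\frac{\min(X,Y)^2}{3\max(X,Y)} .$$
The new speed $s$ of the first particle satisfies $s^2=X^2-x^2+(\varepsilon x+\beta y)^2$.

For radial $\varphi$, the average of $K_\varphi$ over $|v|=r$, $|v_*|=\rho$ is therefore $\bar K_\varphi(r,\rho)=L_\varphi(r,\rho)+L_\varphi(\rho,r)$, where
$$L_\varphi(X,Y)=\frac1{2XY}\iint|x-y|\,[\varphi(s)-\varphi(X)]\,dx\,dy=\frac1{\beta^2XY}\int_0^\infty s\,\ell(s)\,[\varphi(s)-\varphi(X)]\,ds .\tag{2.1}$$

To find $\ell$, restrict by symmetry to $q=\beta(x-y)>0$. Then
$$x=\frac{X^2-s^2}{2q}+\frac q2,\qquad y=\frac{X^2-s^2}{2q}-\frac{\mu q}2,\qquad |x-y|\,dx\,dy=\beta^{-2}s\,ds\,dq .$$
Put $R^2=X^2+Y^2/\mu$ and $\xi=\xi(s)=\sqrt{\mu(R^2-s^2)}$. The constraints $|x|\le X$ and $|y|\le Y$ show that $\ell(s)$ vanishes for $s>R$, and otherwise is the length of
$$\big[\,|X-s|,\ X+s\,\big]\cap\big[\,|Y-\xi|/\mu,\ (Y+\xi)/\mu\,\big].$$
The endpoints cross at $s_\pm=|\varepsilon X\pm\beta Y|$, where $\xi(s_\pm)=|(1+\varepsilon)X\mp\varepsilon Y|$. This gives three zones:

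- $\mathrm B=(0,s_-)$, declared empty unless $\beta Y>\varepsilon X$;
- $\mathrm M=(s_-,s_+)$;
- $\mathrm U=(s_+,R)$, declared empty unless $(1+\varepsilon)X>\varepsilon Y$.

On these zones $\ell$ equals, respectively,
$$2\min(s,X),\qquad (Y+\xi)/\mu-|X-s|,\qquad 2\min(Y,\xi)/\mu ,$$
and it vanishes elsewhere.

Let
$$I(X,Y,s)=XY\,L_{\mathbf 1_{(s,\infty)}}(X,Y),\qquad T=\partial_X^2I,\qquad F=\partial_Y^2I,$$
with derivatives taken inside each zone. We have $\partial_sI=-\beta^{-2}s\ell$ for $s\ne X$, and $I$ vanishes at $s=0$ and $s=\infty$. Integrating, and writing
$$J_1=b^2(\xi+Y)^2(2\xi-Y),\qquad J_2=\beta^{-2}(s-X)^2(2s+X),$$
we obtain the following table.

$$\begin{array}{l|l|l|l}
\text{zone}&6I&T&F\\ \hline
\mathrm B,\ s<X&-4s^3/\beta^2&0&0\\
\mathrm B,\ s>X&6XY^2+2X^3+(2X^3-6Xs^2)/\beta^2&2(1+\beta^{-2})X&2X\\
\mathrm M,\ s<X&J_1-J_2-(Y+X)^3&T_0&F_0\\
\mathrm M,\ s>X&J_1+J_2-(Y-X)^3&T_0+2(1+\beta^{-2})X&F_0+2X\\
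\mathrm U,\ s<X&(4b^2-2)Y^3+6Y(\varepsilon^2X^2-s^2)/\kappa&2\varepsilon^2Y/\kappa&(4b^2-2)Y\\
\mathrm U,\ s>X&4b^2\xi^3&\frac2\kappa(\xi+\mu X^2/\xi)&2b^2(\xi+Y^2/\xi)
\end{array}$$

Here
$$T_0=\frac1\kappa\Big(\xi+\frac{\mu X^2}\xi+\varepsilon^2Y\Big)-(1+\beta^{-2})X,\qquad F_0=\frac{b^2(\xi+Y)^2}\xi-X-Y .$$
All entries vanish outside the zones.

The function $I+XY\nu\mathbf 1_{X>s}=\beta^{-2}\int_s^\infty s'\ell(s')\,ds'$ and its $s$-derivative are continuous across the interfaces, which are graphs over $(X,Y)$. So this function is $C^1$. Its second derivatives carry no singular measure on the interfaces.

We abbreviate
$$[\phi]_a=\int_a^\infty\phi(s)\,s^{-2}\,ds .$$

**Lemma 3.** *On $\mathrm M$ put $p=b(\xi(s_-)-\xi)\geq0$ and $H=\varepsilon X-\beta Y+\beta p$.*

*(a) On $\mathrm M$ we have $H\le s$ and*
$$F_0\ge-H,\qquad T_0\ge-\lambda^2H,\qquad F_0\ge(4b^2-1)Y-X,\qquad T_0\ge\lambda^2(\beta bY-\varepsilon X).$$

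*(b) We have $p\le2\varepsilon bY$ and*
$$\int_{\mathrm M\cap(0,X)}\beta p\,s^{-2}ds\le\tfrac54\beta\min(\varepsilon,\beta Y/X).$$

*(c) If $a\in\overline{\mathrm U}$ and $a\ge X$, then, with $\xi=\xi(a)$,*
$$[T]_a\ge\frac{2\xi}{\kappa aR^2}\Big(X^2+\frac{\xi^2}{3\mu}\Big),\qquad[F]_a\ge\frac{2b^2Y^2\xi}{\mu aR^2}.$$

*(d) $\int_0^\infty(|T|+|F|)\,ds\le CXY$.*

*Proof.* (a) With $z=b(\xi+Y)$ we have $H=X-\beta z$. Hence $\ell\ge0$ gives $H\le s$. The first two bounds follow from $z^2/\xi\ge2z-\xi$ and $X^2/(\beta^2\xi)\ge2X/\beta-\xi$. The last two follow from the AM–GM inequality and $2\sqrt\mu/\kappa\ge(2+\varepsilon^2)/\beta$.

(b) The inequality $\xi\ge\xi(s_+)$ gives $p\le2\varepsilon bY$. For $s<X$ we also have $\xi\ge Y$, so $p\le X-\beta bY$. Together these give $p\le\frac23X$.

The identity $s^2=p(2X-p)+(\varepsilon p-\varepsilon X+\beta Y)^2$ gives $p/s^2\le1/(2X-p)$. The right side is convex in $s$. It equals $1/(2X)$ at $s_-$ and is at most $3/(4X)$, so its mean is at most $5/(8X)$. Finally $|\mathrm M|=2\min(\varepsilon X,\beta Y)$.

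(c) With $y=\xi(a)/(\sqrt\mu\,a)$,
$$\int_a^R\frac{ds}{\xi s^2}=\frac{\xi(a)}{\mu aR^2},\qquad\int_a^R\frac{\xi\,ds}{s^2}=\sqrt\mu\,(y-\arctan y)\ge\frac{\sqrt\mu\,y^3}{3(1+y^2)}=\frac{\xi(a)^3}{3\mu aR^2}.$$

(d) On $\mathrm M$ and on $\mathrm U\cap(X,\infty)$, the point $(s,\xi/\sqrt\mu)$ describes an arc of length $O(\min(X,Y))$ on the circle of radius $R\asymp\max(X,Y)$. So there $\int ds=O(\min(X,Y))$ and $\int ds/\xi=O(\min(X,Y)/R)$. The other rows of the table are immediate. ∎

## 3. The main inequality

Write $\nu_r$ for the derivative of $\nu$ in its first argument. Define
$$N(r,\rho,s)=T(r,\rho,s)+F(\rho,r,s),\qquad P(r,\rho,a)=[N(r,\rho,\cdot)]_a-\frac{2\rho}r\,\nu_r(r,\rho)\,\mathbf 1_{a<r}.$$
We will see that $aP/(r\rho)$ is the Laplacian in $v$ of $\bar K_\varphi$ for $\varphi=(1-a/|v|)_+$, away from $|v|=a$. The next lemma says that it is almost nonnegative. The constants $c$ and $\chi$ will absorb its negative parts.

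**Lemma 4.**

*(a) If $\varepsilon>1/6$, then $P\ge-2c\,\mathbf 1_{a<\rho}$.*

*(b) If $\varepsilon\le1/6$, then $P\ge0$ unless $\max(\rho,\beta r)<a<r$, and in that region $P\ge-0.12\,\beta\rho/r$. Moreover $P\ge\rho/(2a)$ when $\rho<a\le r/3$.*

*Proof.* The function $P$ is homogeneous of degree $0$. So we may take the two speeds to be $1$ and $t\in(0,1)$; in this section $t$ is not time. Put $d=1-t$. If $a>1$, only the last row of the table contributes, and $P\ge0$. Assume from now on that $a<1$.

The zone $\mathrm M$ of the fast particle, $(X,Y)=(1,t)$, is
$$\mathrm M_A=(A_-,A_+),\qquad A_\pm=|\varepsilon\pm\beta t| .$$
That of the slow particle, $(X,Y)=(t,1)$, is
$$\mathrm M_B=(B_-,B_+),\qquad B_\pm=\beta\pm\varepsilon t .$$
We have $A_-\le B_-$ and $t\le A_+\le B_+\le1$. Put
$$\Sigma_A=(\varepsilon-\beta t)_+[\mathbf 1_{\mathrm M_A}]_a,\qquad\Sigma_B=B_-[\mathbf 1_{\mathrm M_B}]_a,\qquad\Pi=\tfrac54\beta\min(\varepsilon,\beta t).$$
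Direct integration and Lemma 3(b) give
$$\Sigma_A\le\frac{2t}{\lambda+t}\mathbf 1_{t<\lambda}\le1,\qquad\Sigma_B=\frac{2\lambda t}{1+\lambda t}\ \text{ if }a\le B_-,\qquad[H\mathbf 1_{\mathrm M_A}]_a\le\Sigma_A+\Pi .\tag{3.1}$$

### Case I: $r=1$, $\rho=t$

Here $T$ belongs to the fast particle and $F$ to the slow one. Lemma 3(a), Lemma 3(c) at $s=1$, and (3.1) give
$$[T]_a-2t\Big(1-\frac{t^2}3\Big)\ge\frac{2\varepsilon^2t}\kappa-E-\lambda^2(\Sigma_A+\Pi)\mathbf 1_{a<A_+},\tag{3.2}$$
where, with $x=t^2/\mu$,
$$E=\frac{2t}{3\kappa}\Big(\frac{2x}{1+x}-(1+\varepsilon)^2x\Big)\le\min\Big\{\frac23(2b^2-1)t^3,\ \frac{2t}{3\kappa}(\sqrt2-1-\varepsilon)_+^2\Big\}.\tag{3.3}$$
The second bound in (3.3) is obtained by maximising over $x\ge0$.

For the slow particle, Lemma 3 gives three bounds:

- $F\ge t+B_-\mathbf 1_{\mathrm M_B}$ on $(t,B_+)$, because $4b^2-1\ge\beta$;
- $F\ge B_--\beta p$ on $\mathrm M_B\cap(0,t)$;
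- $[F]_{B_+}\ge\beta b^2(t-\varepsilon d)_+$, because $\mu R^2\le2/\beta$.

Next, $\lambda^2\Pi\le\frac54\varepsilon^2t$ and $\lambda^2\Sigma_A\le\Sigma_B$. The latter follows from $A_\pm\le B_\pm$ if $a\ge B_-$, and from (3.1) otherwise. Hence, for $a\le B_+$,
$$P\ge-E+t\Big(\frac1{\max(a,t)}-\frac1{B_+}\Big)+\beta b^2(t-\varepsilon d)_+-\frac54\beta\varepsilon\,\mathbf 1_{\max(a,B_-)<t}.\tag{3.4}$$
If $\varepsilon\le1/6$, the last term can be omitted. Indeed it occurs only when $t>B_-\ge\frac23>\lambda$. Then $\Sigma_A=0$, and on $\mathrm M_B\cap(0,t)$ we use $F_0\ge4b^2-2\ge0$ instead.

*The range $a\le A_+$.* The second term of (3.4) is at least $t(B_+-A_+)=\alpha td$. Both $\alpha$ and $\beta b^2$ are at least $(2b^2-1)_+$. Also $td+(t-d/2)_+\ge\frac23t^3$, as one sees by treating $t\le\frac12$ and $t\ge\frac12$ separately. By (3.3), the first three terms of (3.4) have a nonnegative sum. This gives the required lower bound, since $\frac54\beta\varepsilon\le2c$.

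*The range $A_+<a<1$.* Here $P\ge2\varepsilon^2t/\kappa-E$. For $\varepsilon>1/6$ this is nonnegative, because $\sqrt2-1-\varepsilon\le\sqrt3\,\varepsilon$.

For $\varepsilon\le1/6$, (3.3) gives $E\le\frac23(\sqrt2-1)^2\beta t\le0.12\,\beta t$. Suppose in addition that $a\le\beta$. If $t\le\sqrt3\,\varepsilon$, then $E\le\frac23t^3\le2\varepsilon^2t$, so $P\ge0$. Otherwise $\beta b^2(t-\varepsilon d)\ge\frac35\cdot\frac25t\ge E$, and (3.4) gives $P\ge0$.

Finally, for $\varepsilon\le1/6$ and $t<a\le\frac13$, (3.4) gives
$$P\ge t\Big(\frac1a-\frac65-\frac23t^2\Big)\ge\frac t{2a}.$$

### Case II: $r=t$, $\rho=1$

Now $F$ belongs to the fast particle. We claim that
$$[F]_a\ge\beta b^2t^3-\Sigma_A-2c\,\mathbf 1_{\{\varepsilon>1/6\}}.\tag{3.5}$$
By Lemma 3(c), $[F]_1\ge\beta b^2t^3$. The zone $\mathrm M_A$ contributes at least $-\Sigma_A-\Pi$. On $(A_+,1)$ the function $F$ is constant, and this whole interval contributes $(4b^2-2)\,td/(\lambda+t)$.

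The last quantity is negative only if $\varepsilon>\sqrt2-1$. In that case $4td\le\lambda+t$, so it is at least $-\frac1{18}\ge-\frac14\beta\varepsilon$. Since $\Pi+\frac14\beta\varepsilon\le2c$, this proves (3.5) for $\varepsilon>1/6$.

Let $\varepsilon\le1/6$. We may assume $a<A_+$. If $t\ge\frac13$, then $H\le\varepsilon-\beta t+2\varepsilon t\le0$ on $\mathrm M_A$. If $t<\frac13$, then $d/(\lambda+t)\ge\frac54$ and $4b^2-2\ge\beta^2$, so $(A_+,1)$ contributes at least $\Pi$. This proves (3.5).

Since $\frac2t\nu_r(t,1)=\frac43$, it remains to prove the following bound for the slow particle:
$$[T]_a-\tfrac43\mathbf 1_{a<t}+\beta b^2t^3\ge\Sigma_A .\tag{3.6}$$

*The range $t<a<1$.* On $(t,B_-)$ we have $T\ge4t$. On $\mathrm M_B\cap(t,\infty)$, the bound $\xi\ge\varepsilon-(1+\varepsilon)t$ gives
$$T\ge(\varepsilon-t)/\beta+(1+\beta^{-2})t\ge\lambda .$$
This proves (3.6) if $t\ge\lambda$ or $a\ge B_-$.

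Otherwise,
$$[T]_a\ge h(a):=\lambda\Big(\frac1{B_-}-\frac1{B_+}\Big)+4t\Big(\frac1a-\frac1{B_-}\Big).$$
As functions of $1/a$, $h$ is affine and increasing, while $\Sigma_A$ is convex for $a\ge A_-$ and constant for $a\le A_-$. So it suffices to check $h\ge\Sigma_A$ at $B_-$, where it is clear, and at $A_-$. Using $B_--A_-\ge\beta-\varepsilon$ and $A_-B_-\le\beta\varepsilon$, we get
$$h(A_-)\ge\frac{2t}\varepsilon(\lambda^3+2-2\lambda)\ge\frac{2t}{\varepsilon(1+\lambda)}=\frac{2t}\lambda\ge\Sigma_A .$$

*The range $a<t$.* Write $[T]_a=\Gamma+J$, where $J=[T_0\mathbf 1_{\mathrm M_B}]_a$. The table and Lemma 3(c) give
$$B_+\Gamma\ge2\Big(\beta+\frac1\beta\Big)d+\frac{2t^2(t-\varepsilon d)_+}{\kappa t^2+\beta^2}.$$
Since $2t^2(t-\varepsilon d)=(1-2d)\big((1+\varepsilon)t^2+\beta\big)+\beta d^2$, the last fraction is at least $(1-2d)/\beta$. Hence
$$\Gamma\ge\frac{1+\lambda+2\beta d}{1-\varepsilon d}.\tag{3.7}$$
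Moreover,
$$J\ge0\ \text{ if }t\le\tfrac23,\qquad J\ge\lambda^2\big(\Sigma_B-\tfrac25\big)\ \text{ if }t>\tfrac23 .\tag{3.8}$$
The first bound follows from $T_0\ge\lambda^2(\beta b-\varepsilon t)$ and $\beta b\ge\frac13$. For the second, compare $T_0$ with $\lambda^2B_-$. On $s<t$, Lemma 3(a,b) bounds the loss by $\frac5{16}\lambda^2$. On $s>t$ we have $T_0\ge\lambda^2(B_--\beta\varepsilon b)$ with $\beta\varepsilon b\le3-2\sqrt2<\frac7{40}$, so the loss is at most $\frac7{80}\lambda^2$.

Suppose $t<\lambda$. Then (3.7) gives $\Gamma\ge2+d$. If $t\le\frac23$, then $[T]_a-\frac43\ge1\ge\Sigma_A$. If $t>\frac23$, we have
$$\Sigma_A-\lambda^2\Sigma_B\le1-\lambda^2t^2 .$$
For $a\le B_-$ this follows from (3.1). For $a>B_-$ the left side is nonpositive, because $\varepsilon-\beta t\le\lambda^2B_-$ whenever $t\ge\frac13$. Therefore
$$[T]_a-\tfrac43-\Sigma_A\ge\tfrac23-t+t^2\big(t^2-\tfrac25\big)=\big(t^2-\tfrac12\big)^2+\tfrac35\big(t-\tfrac56\big)^2\ge0 .$$

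Suppose $t\ge\lambda$, so that $\Sigma_A=0$. If $t\le\frac23$, then $\Gamma\ge1+d\ge\frac43$. If $t>\frac23$, the left side of (3.6) is at least
$$\tfrac35\lambda+2\beta d+\beta b^2(1-3d)-\tfrac13 .$$
This is affine in $d\in[0,\frac13]$ and nonnegative at $d=\frac13$. It is also nonnegative at $d=0$: use $\beta b^2\ge\frac35$ if $\lambda\le\frac15$, and $\beta b^2\ge\frac29$ otherwise. This proves (3.6). ∎

## 4. The comparison principle

Let $\varphi$ be locally bounded on $[0,\infty)$. Suppose that $\mathfrak m=(r^2\varphi')'$ is a measure on $(0,\infty)$ with $\int_0^1r^{-1}|\mathfrak m|(dr)<\infty$. Define
$$\Omega\varphi=\frac{\mathfrak m}r\quad\text{if }\chi=0,\qquad\quad\Omega\varphi(r)=\gamma r^{-\gamma-2}\int_0^rs^\gamma\,\mathfrak m(ds)\quad\text{if }\chi=\frac1\gamma>0 .$$
The function $\varphi=\int\psi_a\,\omega(a)\,da$ satisfies
$$r^2\varphi'=\chi r^2\omega+\int_0^ra\,\omega(a)\,da,\tag{4.1}$$
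and hence $\Omega\varphi=\omega$. Conversely, $\varphi-\int\psi_a\,\Omega\varphi(a)\,da$ has the form $A+B/r$ and is bounded near $0$, so it is constant. Thus for isotropic $h$ of zero mass,
$$\int\varphi\,h\,dv=\int_0^\infty\Theta_h\,\Omega\varphi\,da .\tag{4.2}$$
In particular $\Theta_h$ determines $h$. Note also that
$$\Omega r^k=\frac{k(k+1)}{1+(k+1)\chi}\,r^{k-1}.$$

**Proposition 5.** *For almost all $a,\rho>0$, the function*
$$\Phi^{a,\rho}(r)=\bar K_{\psi_a}(r,\rho)+\nu(a,\rho)\psi_a(r)+c\,\frac a\rho\,\mathbf 1_{\rho>a}\;r$$
*satisfies $\Omega\Phi^{a,\rho}\ge0$.*

*Proof.* Let $\Phi_s=\bar K_{\mathbf 1_{(s,\infty)}}(\cdot,\rho)+\nu(s,\rho)\mathbf 1_{(s,\infty)}$. By Section 2, $\Phi_s$ is continuous and
$$(r^2\Phi_s')'=\frac r\rho N(r,\rho,s)-s^2\nu_r(s,\rho)\,\delta_s .$$
We superpose these identities using $\psi_a=\chi\mathbf 1_{(a,\infty)}+a\int_a^\infty\mathbf 1_{(s,\infty)}s^{-2}ds$. Replacing $\nu(s,\rho)$ by $\nu(a,\rho)$ in the superposition contributes a second term $-a\nu_r\mathbf 1_{r>a}$. For $\Phi=\Phi^{a,\rho}$ we obtain
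$$(r^2\Phi')'=\frac r\rho\Big(aP(r,\rho,a)+\chi N(r,\rho,a)+2ca\mathbf 1_{\rho>a}\Big)-\chi a^2\nu_r(a,\rho)\,\delta_a .$$
For $\varepsilon>1/6$ we have $\chi=0$, and Lemma 4(a) finishes the proof.

Now let $\varepsilon\le1/6$, so that $\gamma=1/\varepsilon\ge6$, $\mu\le\frac75$ and $\lambda\le\frac15$. Scale to $a=1$ and put $V(r)=P+\varepsilon N+2c\mathbf 1_{\rho>1}$. We must show that
$$W(r):=\gamma\int_0^rs^{\gamma+1}V(s)\,ds-\rho\,\nu_r(1,\rho)\mathbf 1_{r>1}\ \ge0 .$$
By the table and Lemma 3(a), $T$ and $F$ can now be negative only in the zone $\mathrm M$ of the faster particle. There, at $s=1$, we have $F\ge-1$ and $T\ge-\lambda^2$.

**The case $\rho>1$.** Lemma 4(b) and $2c\ge\varepsilon$ give $V\ge0$. Since $\rho\,\nu_r(1,\rho)=\frac23$, it suffices to prove that
$$\gamma\int_0^1r^{\gamma+1}V\,dr\ge\tfrac23 .\tag{4.3}$$
For $r<1$, (3.5) gives $V\ge[T]_1+\varepsilon T(1)-\Sigma_A$, where $T=T(r,\rho,\cdot)$. Here $\Sigma_A\le1$, and $\Sigma_A=0$ unless $1/\rho<2\varepsilon\le\frac13$.

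Let $\bar s$ be the largest speed that the particle of speed $r$ can reach in the collision. It is nondecreasing in $\rho$, and $\bar s\ge\beta\rho$. The table gives $T\ge4r$ on $(r,\bar s)$.

If $\rho>3$, then $\bar s\ge\frac52$ and $V\ge\frac{12}5r-1$. The left side of (4.3) is then at least $\frac\gamma{\gamma+3}(\frac{12}5-\frac98)>\frac23$.

If $\rho\le3$, put $y=\frac75r^2-\frac25$. When $y>0$, comparison with $\rho=1$ gives $\bar s^2\ge r^2+1/\mu\ge1+\frac57y$. By concavity, $1-1/\bar s\ge0.23\,y$. So $V\ge(0.9+4/\gamma)\,ry$ for all $r<1$, and the left side of (4.3) is at least
$$\frac{0.9\gamma+4}{\gamma+5}\cdot\frac{\gamma+2.2}{\gamma+3}\ge0.8\cdot0.9>\frac23 .$$

**The case $\rho<1$.** For $r<1$, all contributions to $V$ are nonnegative. Put $\xi=(\rho^2-\mu(1-r^2))_+^{1/2}$. Where $\xi>0$ we have $r^2>2\varepsilon b$, so $s=1$ lies in the zone $\mathrm U$ of $(X,Y)=(r,\rho)$. There $T=\frac2\kappa(r\xi)'$. Lemma 3(c) gives
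$$V\ge2\Lambda r^2\Big(\xi+\frac{(r\xi)'}\gamma\Big),\qquad\Lambda=\frac{1+\rho^2/3}{1+\rho^2}.$$
Integrating by parts and using $\xi\le\rho$, we find
$$W(1^-)\ge2\Lambda\Big(\rho-3\int_0^1r^{\gamma+3}\xi\,dr\Big)\ge1.4\,\Lambda\rho .$$
By the AM–GM inequality in the variable $1+\rho^2$,
$$W(1^+)\ge\rho\Big(1.4\Lambda-1+\frac{\rho^2}3\Big)\ge\frac\rho3\big(2\sqrt{2.8}-2.6\big)>0.24\,\rho .$$

For $r>1$, the function $P$ can be negative only on $(1,1/\beta)$. By Lemma 4(b), this lowers $W$ by at most $0.12\,\rho(\beta^{-\gamma}-1)\le0.24\,\rho$, since $\beta^{-\gamma}\le(6/5)^6<3$.

The function $N$ can be negative only if $s=1$ lies in the zone $\mathrm M$ of the fast particle, which forces $|\varepsilon r-1|<\beta\rho$. There $N\ge2\rho-\lambda^2$. So negativity requires $\rho<\frac1{50}$, and hence $r>5$. This proves $W\ge0$ on $(0,5]$. It also gives
$$\int rN_-\,dr\le\lambda^2\,\frac{2\beta\rho}{\varepsilon^2}\le2.4\,\rho .$$
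Finally, $P\ge\rho/2$ for $r\ge3$. Hence for $r>5$,
$$W(r)\ge W(3)+4.5\,\rho\,(r^\gamma-3^\gamma)-2.4\,\rho\,r^\gamma>0 .\qquad∎$$

Put $w=\Omega(r+r^2)$, so that $w(a)\asymp1+a$. For an isotropic density $S$, the collision frequency $\nu_S=|\cdot|*S$ satisfies
$$\max(r,m_1(S))\le\nu_S(r)\le r+m_1(S).$$

**Proposition 6.** *On a time interval, let $S_s$ be isotropic densities, continuous in $L^1_2$, and let $\zeta(s)$ be continuous. Let $h_s$ be real, isotropic, of zero mass and continuous in $L^1_3$, and suppose that*
$$\partial_sh=2Q(S,h)-\zeta\operatorname{div}(vh)-c\,m_1(h)\operatorname{div}(vS).\tag{4.4}$$
*Then*
$$\frac d{ds}\int(\Theta_h)_+\,w\,da\le C\int(\Theta_h)_+\,w\,da,$$
*where $C$ depends only on upper bounds for $|\zeta|$ and $m_2(S)$.*

*Proof.* The dual operator of (4.4) is
$$\mathcal L^*\varphi=\int\big[\bar K_\varphi(r,\rho)+c\,r\rho\,\varphi'(\rho)\big]\tilde S(\rho)\,d\rho+\zeta r\varphi',$$
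where $\tilde S=4\pi\rho^2S$ is the speed density. For $\varphi=\int\psi_a\,\omega(a)\,da$, formula (4.1) gives
$$\Omega\mathcal L^*\varphi=\zeta(r\omega)'-\nu_S\,\omega+\int k(r,a)\,\omega(a)\,da,\tag{4.5}$$
where
$$k(r,a)=\int\Omega\Phi^{a,\rho}(r)\,\tilde S(\rho)\,d\rho+\frac{2c\chi}{1+2\chi}\,a\tilde S(a).$$
By Proposition 5, $k\ge0$.

Apply (4.5) to $\varphi=r+r^2$. We have $\Omega\bar K_{r^2}\le0$, because $-|u|^3$ is superharmonic. Lemma 3(d) gives $(r^2\partial_r\bar K_r)'\le\frac r\rho\int N\,ds\le Cr^2$, so $\Omega\bar K_r\le Cr$. Therefore
$$\int k(r,a)\,w(a)\,da\le(\nu_S(r)+C)\,w(r).\tag{4.6}$$

Now take $\omega\in C_c^\infty(0,\infty)$. By (4.2) and (4.5), $\Theta=\Theta_h$ is a distributional solution of
$$\partial_s\Theta+\zeta a\,\partial_a\Theta+\nu_S\Theta=\int k(r,a)\,\Theta(r)\,dr=:k^*\Theta .\tag{4.7}$$
Since $h\in L^1_3$, we have $\Theta\in L^1((1+a)^2da)$. By (4.6), both $\nu_S\Theta$ and $k^*\Theta$ lie in $L^1(w\,da)$, locally uniformly in time. The chain rule along characteristics gives
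$$\partial_s\Theta_++\zeta a\,\partial_a\Theta_++\nu_S\Theta_+\le k^*\Theta_+ .$$
Integrate against $w$, and use (4.6) and $0\le(aw)'\le2w$. ∎

**Proof of Theorem 2.** The difference $h=g-\tilde g$ solves (4.4) with $S=(g+\tilde g)/2$ and $\zeta=c\,m_1(S)$. Initially $(\Theta_h)_+=0$. Apply Proposition 6 and Gronwall's lemma. ∎

## 5. Convergence and uniqueness

For speeds $r\ge\rho$, the angular mean of $|u|^3$ is $r^3+2r\rho^2+\rho^4/(5r)$. This is at least $\frac85r\rho(r+\rho)$, because $x^4+2x^2-8x+5=(x-1)^2(x^2+2x+5)$. Together with Jensen's inequality, this gives for isotropic densities
$$\iint|u|^3ff_*>\tfrac{16}5\,m_1m_2,\qquad\iint|u|^3ff_*\ge(2m_2)^{3/2}.\tag{5.1}$$
Thus (1.3) gives $m_2(f_t)\le Ct^{-2}$. By (F2) and scaling,
$$m_k(f_t)\le C_k\,t^{-k}\qquad(k\ge0,\ t>0).\tag{5.2}$$

### Step 1: weak convergence

In this step we may shift time, and so assume that $f_0$ has all moments. Put
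$$\theta(t)=\exp\Big(c\int_0^tm_1(f_{t'})\,dt'\Big),\qquad s=\int_0^t\frac{dt'}{\theta(t')},\qquad g_s=D_{\theta(t)}f_t .$$
Then $g$ solves (1.2). By (5.1), it still cools:
$$\frac d{ds}m_2(g)=-\frac{\beta\varepsilon}2\iint|u|^3gg_*+2c\,m_1m_2\le-\frac{\beta\varepsilon}{32}\,(2m_2(g))^{3/2}.$$
So $m_2(g_s)\le\min(m_2(f_0),Cs^{-2})$. Since $d\theta/dt=c\,m_1(g_s)$ is bounded, $s\to\infty$ as $t\to\infty$.

For $A\ge1$, the family $D_Ag_{As}$ also solves (1.2). Moreover $g_0\preceq D_Ag_0$, because each $\psi_a$ is nondecreasing. Theorem 2 gives $g_s\preceq D_Ag_{As}$. Dilations preserve the order, so
$$\hat g_s:=D_sg_s\quad\text{is nondecreasing in $s$ for }\preceq .$$
Consequently $\Theta_{\hat g_s}$ converges pointwise. By (4.2), $m_1(\hat g_s)$ and $m_2(\hat g_s)$ are nondecreasing, and we have seen that they are bounded. Hence $\hat g_s$ is tight and, by (4.2), converges weakly to a probability measure. Its first moment is positive.

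Finally,
$$\frac d{dt}(s\theta)=1+c\,m_1(\hat g_s),$$
so $s\theta/t$ has a finite positive limit. Therefore $D_tf_t=D_{t/(s\theta)}\,\hat g_s$ converges weakly to an isotropic probability measure $G$ with $m_1(G)>0$. By (5.2), all moments converge.

### Step 2: strong convergence

The function $\bar f_\tau=D_tf_t$, with $t=e^\tau$, solves
$$\partial_\tau\bar f+\operatorname{div}(v\bar f)=Q(\bar f,\bar f)=Q^+(\bar f,\bar f)-\nu_{\bar f}\,\bar f .$$
Its limit $G$ is therefore a stationary weak solution.

By (2.1), the speed density of $Q^+(f,f)$ is the integral of $s\ell(s)/(\beta^2XY)$ against $f\otimes f$. By the formulas for $\ell$ and Scheffé's lemma, this kernel extends to a continuous map from $(X,Y)\in[0,\infty)^2$ into $L^1(ds)$, with norm $\nu(X,Y)$. Hence $Q^+(\bar f_\tau,\bar f_\tau)\to Q^+(G,G)$ in $L^1$. Also $\nu_{\bar f_\tau}\to\nu_G$ uniformly.

The measure $h=\bar f-G$ solves
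$$\partial_\tau h+\operatorname{div}(vh)+\nu_{\bar f}\,h=Q^+(\bar f,\bar f)-Q^+(G,G)+(\nu_G-\nu_{\bar f})\,G .$$
The right side tends to $0$ in total variation, and $\nu_{\bar f}\ge m_1(G)/2$ for large $\tau$. Duhamel's formula gives $h\to0$ in total variation. So $G$ is a density, and hence a profile. By (5.2) and interpolation,
$$\bar f_\tau\to G\quad\text{in every }L^1_k .\tag{5.3}$$

### Step 3: properties of any isotropic profile

Let $G$ be any isotropic profile. By (F2) it has all moments. Testing its equation with $|v|^2$ and using (5.1) gives $\beta\varepsilon\,m_1(G)<\frac54$. Hence
$$\delta:=1-c\,m_1(G)>\tfrac1{16}.\tag{5.4}$$
Conservation of momentum gives
$$-K_{|v|}\le|u|\,\big(|v|+|v_*|-|v+v_*|\big)\le4|v||v_*| .$$
Testing with $|v|$ therefore gives $m_1(G)\ge\frac12$.

Let $U_\tau$ be the semigroup generated by $-\operatorname{div}(v\,\cdot)-\nu_G$. Then
$$G=\int_0^\infty U_\tau Q^+(G,G)\,d\tau .$$
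So $G$ has unbounded support. By Newton's theorem, the mean of $|u|/|v'|$ over the collision sphere is at most $2/\beta$. Hence
$$m_{-1}(|Q^+(f,g)|)\le\frac2\beta\|f\|_{L^1}\|g\|_{L^1},\qquad m_{-1}(|U_\tau h|)\le e^{-3\tau/2}\,m_{-1}(|h|),\tag{5.5}$$
where the second bound uses $\nu_G\ge\frac12$. It follows that $m_{-1}(G)<\infty$.

### Step 4: uniqueness

Let $G_1,G_2$ be isotropic profiles, with constants $\delta_1,\delta_2$ as in (5.4). Put $\hat G_i=D_{1/\delta_i}G_i$. Then $1+c\,m_1(\hat G_i)=1/\delta_i$, and $\hat G_i$ is a stationary solution of
$$\partial_\tau g=Q(g,g)-\big(1+c\,m_1(g)\big)\operatorname{div}(vg).$$
The family $D_\theta\hat G_1$, with $\theta=e^\tau/(1+e^\tau)$, solves the same equation for all $\tau\in\mathbb R$. Thus $h=D_\theta\hat G_1-\hat G_2$ solves (4.4), with $\zeta$ and $m_2(S)$ bounded uniformly in $\tau$. By Proposition 6, the quantity $y(\tau)=\int(\Theta_h)_+\,w\,da$ satisfies
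$$y(\tau)\le e^{C(\tau-\tau_0)}\,y(\tau_0)\qquad(\tau_0<\tau).\tag{5.6}$$

We now use
$$\min(1,a/r)\le1+\chi-\psi_a(r)\le(1+\chi)\,a/r .\tag{5.7}$$
It gives
$$\Theta_h(a)\le(1+\chi)\,a\,m_{-1}(\hat G_2)-\min(1,a/\theta)\int\min(1,|v|^{-1})\,\hat G_1\,dv .$$
So there is $a_0>0$ such that $\Theta_h\le0$ on $(0,a_0]$ whenever $\theta\le a_0$. For $a>a_0$ and every $k$,
$$\Theta_h(a)\le\Theta_{\hat G_1}(a/\theta)\le C_k(\theta/a)^k .$$
Hence $y(\tau_0)=O(e^{k\tau_0})$ as $\tau_0\to-\infty$, for every $k$. By (5.6), $y\equiv0$.

Letting $\tau\to\infty$ gives $\hat G_1\preceq\hat G_2$. By symmetry $\hat G_1=\hat G_2$. Then $\delta_1=\delta_2$, and so $G_1=G_2$. Together with Step 2, this proves Theorem 1(1).

## 6. The rate of convergence

Let $\mathcal X$ be the space of complex isotropic functions in $L^1(w_0\,dv)$, where $w_0=1+10^{-4}|v|^4$. Let $\mathcal X_0$ be the subspace of zero mass. The linearised operator is
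$$\mathcal Lh=2Q(G,h)-\operatorname{div}(vh)=-\operatorname{div}(vh)-\nu_Gh+\mathcal Kh,\qquad\mathcal Kh=2Q^+(G,h)-G\,\nu_h .$$
As in [MM3], we split it into a dissipative part and a compact part. We then locate its eigenvalues by comparison.

### The essential growth bound

Write $\mathcal Kh=\int e_{|v|}\,h(v)\,dv$. As in Step 2, the map $r\mapsto e_r\in\mathcal X$ is continuous on $[0,\infty)$. So $\mathcal K\mathbf 1_{|v|\le A}$ is compact for every $A$.

In an elastic collision with $v_*=0$, the mean of $|v'|^4+|v_*'|^4$ is $\frac23|v|^4$. The convexity remark in (F2) therefore gives
$$\limsup_{r\to\infty}\frac{\|e_r\|_{\mathcal X}}{r\,w_0(r)}\le\varepsilon+\frac23\beta\le\frac56 .$$
On the other hand,
$$\frac d{d\tau}\|U_\tau h\|_{\mathcal X}=-\int\varpi\,w_0\,|U_\tau h|\,dv,\qquad\varpi=\nu_G-\frac{rw_0'}{w_0}\ge\max\big(\tfrac14,\,r-4\big).$$
Choose $A$ so that $\|e_r\|_{\mathcal X}\le\frac67(\varpi-\frac14)w_0$ for $r>A$. Then
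$$\int_0^\infty\big\|\mathcal K\mathbf 1_{|v|>A}\,e^{\tau/4}U_\tau h\big\|_{\mathcal X}\,d\tau\le\tfrac67\|h\|_{\mathcal X}.$$
By the Miyadera–Voigt theorem [EN, §III.3], the operator $\mathcal L-\mathcal K\mathbf 1_{|v|\le A}$ generates a semigroup. Its Dyson–Phillips series bounds its norm by $7e^{-\tau/4}$.

Compact perturbations do not change the essential growth bound. Moreover, the growth bound is the maximum of the essential growth bound and the real parts of the eigenvalues [EN, §IV.2]. So $e^{\tau\mathcal L}$ has essential growth bound at most $-\frac14$, both on $\mathcal X$ and on the invariant subspace $\mathcal X_0$.

### Excluding slow eigenvalues

Let $Z=-\operatorname{div}(vG)=-Q(G,G)$, which lies in every $L^1_k$. Differentiating the identity $Q(D_\theta G,D_\theta G)=\theta\operatorname{div}(vD_\theta G)$ at $\theta=1$ gives $\mathcal LZ=-Z$.

The operator $\mathcal L_ch=\mathcal Lh+c\,m_1(h)Z$ is the right side of (4.4) with $S=G$ and $\zeta=1$. Since $m_1(Z)=m_1(G)$, we have $\mathcal L_cZ=-\delta Z$. Also
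$$\Theta_Z(a)=-a\,\Theta_G'(a)\ge a\int_{|v|>a}\frac G{|v|}\,dv>0 .\tag{6.1}$$

Suppose that $\mathcal Lh=zh$, with $0\ne h\in\mathcal X_0$ and $\operatorname{Re}z>-\min(\delta,\frac14)$. Then
$$\tilde h=h+\frac{c\,m_1(h)}{z+\delta}\,Z$$
satisfies $\mathcal L_c\tilde h=z\tilde h$. It is nonzero because $z\ne-1$.

We have $h=\int_0^\infty e^{-z\tau}U_\tau\mathcal Kh\,d\tau$, so (5.5) gives $m_{-1}(|h|)<\infty$. By (5.7), $|\Theta_h(a)|\le Ca$. By (6.1), for every $A_1$ there is therefore a constant $B$ such that
$$Y=\big(|\Theta_{\tilde h}|-B\,\Theta_Z\big)_+$$
vanishes on $(0,A_1]$.

Equation (4.7), the positivity of $k$ and $\operatorname{Re}z\ge-\delta$ give
$$-\delta Y+aY'+\nu_GY\le k^*Y .$$
Test this with $\Omega r^2$ and use (4.5):
$$0\le\int Y\;\Omega\big(\delta r^2+\mathcal L^*r^2\big)\,da,\qquad\mathcal L^*r^2=-\beta\varepsilon\,|\cdot|^3*G+2r^2+2c\,m_2(G)\,r .$$
Here $\mathcal L^*$ is the dual operator from Section 4. Since $\Delta(|\cdot|^3*G)=12\nu_G\ge\Delta r^3$, the factor multiplying $Y$ is at most $-\beta\varepsilon\,\Omega r^3+C(1+a)$. This is negative for $a>A_1$ if $A_1$ is large enough. With that choice of $A_1$, we conclude that $Y=0$, that is,
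$$|\Theta_{\tilde h}|\le B\,\Theta_Z .$$

Now apply Proposition 6 to $\operatorname{Re}(e^{i\phi+z\tau}\tilde h)-Be^{-\delta\tau}Z$ for every real $\phi$. It gives
$$e^{\tau\operatorname{Re}z}\,|\Theta_{\tilde h}|\le Be^{-\delta\tau}\,\Theta_Z\qquad(\tau\ge0).$$
Since $\operatorname{Re}z>-\delta$, this forces $\Theta_{\tilde h}=0$. Hence $\tilde h=0$, a contradiction.

By (5.4), there is therefore $\omega_1>\frac1{16}$ with $\|e^{\tau\mathcal L}\|_{\mathcal X_0\to\mathcal X_0}\le Ce^{-\omega_1\tau}$.

### End of the proof of Theorem 1

The function $h=\bar f-G\in\mathcal X_0$ solves $\partial_\tau h=\mathcal Lh+Q(h,h)$, and
$$\|Q(h,h)\|_{\mathcal X}\le C\,\|h\|_{L^1_5}\,\|h\|_{\mathcal X}.$$
By (5.3), $\|h_\tau\|_{L^1_5}\to0$. Duhamel's formula and Gronwall's lemma, started at a sufficiently late time, give $\|h_\tau\|_{\mathcal X}\le Ce^{-\omega_2\tau}$ for some $\omega_2>\frac1{16}$. Interpolating with the moment bounds (5.2) gives $\|h_\tau\|_{L^1_k}\le C_ke^{-\tau/16}$ for every $k$. Since $t=e^\tau$, this is Theorem 1(2). ∎
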